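# Large gap asymptotics for holes with corners in the random normal matrix model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the probability that a random normal matrix of size $n$ has no eigenvalues in a piecewise smooth Jordan domain in the bulk. Neither the potential nor the hole is assumed to be symmetric. We show that this probability equals
$$\exp\big(C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n+C_6\log\log n+O(1)\big),$$
and we compute all six coefficients. The last two depend only on the angles of the hole. A corner contributes to $C_5$ through an explicit function of its angle, which is not differentiable at $\pi/2$. Each right angle contributes $2/9$ to $C_6$. For polygonal holes only $C_1$ was known, even in the Ginibre ensemble.

## 1. Introduction and statement of results

Let $z_1,\dots,z_n\in\mathbb C$ have joint density
$$\frac1{Z_n}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^ne^{-nQ(z_j)},\tag{1.1}$$
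where $Q$ is lower semicontinuous and $Q(z)\ge(2+\epsilon)\log|z|$ for some $\epsilon>0$ and all large $|z|$. The choice $Q=|z|^2$ gives the Ginibre ensemble. As $n$ grows, the points fill the support $S$ of the equilibrium measure $\mu$. Our subject is the gap probability
$$\mathcal P_n(U)=\mathbb P\big(\#\{j:z_j\in U\}=0\big).$$

For the Ginibre ensemble and a centered disk of radius $r<1$, Forrester [11] found
$$\log\mathcal P_n=-\frac{r^4}4n^2-\frac{r^2}2n\log n+r^2\big(1-\log(r\sqrt{2\pi})\big)n+\sqrt2\,r\mathcal J\sqrt n+o(\sqrt n),\tag{1.2}$$
where
$$\mathcal J=\int_{-\infty}^0\log\frac{\operatorname{erfc}y}2\,dy+\int_0^\infty\log\big(\sqrt\pi\,ye^{y^2}\operatorname{erfc}y\big)\,dy .$$
Charlier [8] reached the term of order one for $Q=|z|^{2b}$ and unions of centered annuli. In particular, he showed that the next term in (1.2) is $\frac13\log n$. Other rotation-invariant models are treated in [6, 17]. In these works, symmetry factorizes $\mathcal P_n$ into one-dimensional integrals.

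Much less is known without symmetry. Adhikari and Reddy [2], Adhikari [1] and Charlier [9] determined the coefficient of $n^2$, with explicit values for equilateral triangles, rectangles and sectors. It is noted in [9] that no subleading term was available unless both $Q$ and $U$ are rotation-invariant.

The particles expelled from $U$ settle on $\partial U$ according to a balayage measure. Charlier and Lenells [10] described this measure near a corner, and suggested that corners lead to new universality classes. In critical systems, corners are expected to add logarithms to the free energy [7]. Johansson and Viklund [14] proved such a formula, with error $o(\log n)$, for a gas confined to a piecewise analytic domain with no external field.

We make the following assumptions.

1. $U$ is a Jordan domain bounded by finitely many regular arcs, each $C^\infty$ up to its endpoints. They meet at corners $p_1,\dots,p_N$, $N\ge0$, with interior angles $\pi\alpha_i\in(0,2\pi)$.
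2. $\overline U$ lies in the interior of $S$, the potential $Q$ is $C^\infty$ near $\overline U$, and $q:=\Delta Q/4>0$ on $\overline U$.

Thus $d\mu=q\,d^2z/\pi$ near $\overline U$. Define $u$ and $\sigma$ by
$$\Delta u=-\Delta Q\ \text{ in }U,\qquad u=0\ \text{ on }\partial U,\qquad \sigma=\frac{|\nabla u|}{4\pi}\ \text{ on }\partial U .\tag{1.3}$$
Then $\sigma\,ds$ is the balayage of $\mu|_U$.

**Theorem 1.1** (Holes with corners). *As $n\to\infty$,*
$$\log\mathcal P_n(U)=C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n+C_6\log\log n+O(1),$$
*where*
$$\begin{aligned}
C_1&=-\frac12\int_Uu\,d\mu,\qquad C_2=-\frac{\mu(U)}2,\\
C_3&=\int_U\Big(1+\frac12\log\frac q{2\pi}\Big)d\mu-\int_{\partial U}\sigma\log(2\pi\sigma)\,ds,\\
C_4&=\frac{\mathcal J}{\sqrt2\,\pi}\int_{\partial U}\sqrt q\,ds,\\
C_5&=\frac13+\sum_{i=1}^N\mathfrak c(\alpha_i),\qquad C_6=\frac29\,\#\{i:\alpha_i=\tfrac12\},
\end{aligned}$$
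*and*
$$\mathfrak c(\alpha)=\begin{cases}\dfrac{(1-2\alpha)^2}{16\alpha}-\dfrac{(1-\alpha)^2}{24\alpha}+\dfrac{\cot\pi\alpha}{2\pi},&0<\alpha\le\frac12,\\[3mm]-\dfrac{(1-\alpha)^2}{8(2-\alpha)},&\frac12\le\alpha<2.\end{cases}$$

**Remark 1.2.** For every rectangle and every admissible $Q$, the last two terms are $\frac14\log n+\frac89\log\log n$. For a half-disk they are $\frac7{24}\log n+\frac49\log\log n$. For an equilateral triangle, $C_5=\frac{11}{48}+\frac{\sqrt3}{2\pi}$ and $C_6=0$. The function $\mathfrak c$ is continuous at $\frac12$, where its one-sided derivatives are $-\frac38$ and $\frac5{72}$.

**Remark 1.3.** The small-angle behavior can be checked heuristically against [8, Theorem 1.1]. There, the constant term for a thin annulus of length $L$ and width $d$ behaves like $(\frac\pi{24}+\frac1\pi)L/d$. Summing this along a thin wedge, down to distance $n^{-1/2}$ from its tip, predicts $\alpha\,\mathfrak c(\alpha)\to\frac1{48}+\frac1{2\pi^2}$ as $\alpha\to0$. This agrees with the theorem.

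**Remark 1.4.** For finitely many such holes with disjoint closures, the expansions add (see the comment after Lemma 2.3). We do not identify the bounded term. Cusps, multiply connected holes and holes meeting $\partial S$ are not covered.

**Method of proof.** We first prove an exact formula for smooth holes (Proposition 3.4). It expresses the gap probability through a sequence of extremal problems, a Brownian loop integral and the Loewner energy. We then squeeze $U$ between two smooth holes, by rounding each corner at the scale on which it receives about one expelled particle. This scale is $n^{-1/2}$, $(n\log n)^{-1/2}$ or $n^{-\alpha}$, according as $\alpha<\frac12$, $\alpha=\frac12$ or $\alpha>\frac12$. The change of scale causes the transition at the right angle.

The shape of the exact formula was suggested by anomaly and gluing formulas for determinants [5, 15], although we do not use them. Outer functions serve as trial functions, as in Szegő's theory and in [13].

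## 2. Preliminaries

We may assume $0\in U$. For functions on the unit circle, $\langle f\rangle$ is the mean and $\|f\|_{1/2}^2=\sum_k|k||\hat f(k)|^2$.

Let $V\ni0$ be a smooth Jordan domain, with exterior $\Omega$, outward normal $\nu$ and boundary curvature $\kappa$. Let $\varphi:\mathbb D\to V$ and $\psi:\{|w|>1\}\to\Omega$ be conformal maps fixing $0$ and $\infty$, respectively. We identify $\partial V$ with the circle through $\varphi$. The Loewner energy [20, 21] is
$$I(V)=\frac1\pi\int_{|w|<1}\Big|\frac{\varphi''}{\varphi'}\Big|^2+\frac1\pi\int_{|w|>1}\Big|\frac{\psi''}{\psi'}\Big|^2+4\log\Big|\frac{\varphi'(0)}{\psi'(\infty)}\Big| .$$

**Lemma 2.1** ([20, Chapter 2]). *Let $Tf(z)=-\frac1\pi\int_\Omega f(\zeta)(z-\zeta)^{-2}d^2\zeta$, acting from $L^2(\Omega)$ to the Bergman space of $V$. Then $1-TT^*$ is of trace class and $\det TT^*=e^{-I(V)/12}$.*

In the Grunsky notation of [20], $TT^*$ is $B_2B_2^*=1-B_1B_1^*$.

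**Lemma 2.2** ([18, Theorem 1.2]). *For a bounded piecewise smooth planar domain with angles $\pi\gamma_i\in(0,2\pi)$, the Dirichlet heat trace at time $\tau\to0$ is*
$$a\tau^{-1}+a'\tau^{-1/2}+\frac1{12\pi}\int\kappa\,ds+\sum_i\frac{1-\gamma_i^2}{24\gamma_i}+o(1).$$

Next we pass to an infinite process. Choose a smooth $\tilde Q$ with $\Delta\tilde Q>0$ on $\mathbb C$, equal to $Q$ on a neighborhood $\mathcal N\Subset\operatorname{int}S$ of $\overline U$, and equal to $C|z|^2+\text{const}$ near infinity.

To construct $\tilde Q$, cut off $Q$ and add a large multiple of a subharmonic function which vanishes near $\overline U$ and is strictly subharmonic slightly further out. For the latter, take a convex function of the squared modulus of the exterior conformal map of $U$, and glue it to $|z|^2-\text{const}$ by a regularized maximum.

For real $n>0$ let
$$B=\partial+\tfrac n2\partial\tilde Q,\qquad\mathcal F=\ker B=\{\overline Fe^{-n\tilde Q/2}\in L^2(\mathbb C):F\text{ entire}\}.$$
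Let $\Pi$ be the orthogonal projection onto $\mathcal F$, and put $\tilde{\mathcal P}_n(U)=\det(1-1_U\Pi1_U)$. This is the gap probability of a determinantal process, so it decreases when $U$ grows.

**Lemma 2.3.** *For some $c>0$, $\ \log\mathcal P_n(U)=\log\tilde{\mathcal P}_n(U)+O(e^{-c\sqrt n})$.*

*Proof.* The probability $\mathcal P_n(U)$ is the same determinant for the space of functions $\overline Fe^{-nQ/2}$ with $\deg F<n$. Denote the two spaces, in either order, by $\mathcal F_1,\mathcal F_2$, and their projections by $\Pi_1,\Pi_2$.

Let $\vartheta$ be smooth, zero near $\overline U$ and one outside a compact subset of $\mathcal N$. Put $W=e^{c_0\sqrt n\vartheta}$ with $0\le c_0\le1$. Suppose $v$ is smooth in $\mathcal N$ and agrees with an element of $\mathcal F_k$ outside a compact subset of $\mathcal N$. For large $n$, Hörmander's estimate gives $v'$ with
$$v-v'\in\mathcal F_k,\qquad\|W^{-1/2}v'\|\le Cn^{-1/2}\|W^{-1/2}Bv\|_{L^2(\mathcal N)}.\tag{2.1}$$
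In the polynomial case one uses, as in [3], the subharmonic weight $\check Q=2\int\log|\cdot-\zeta|\,d\mu(\zeta)+\text{const}$. It equals $Q$ on $\mathcal N$, is at most $Q$ almost everywhere, and grows like $\log|z|^2$.

For $f\in L^2(U)$ put $Ef=f-\Pi_1f$. Following Berndtsson's weighted argument [4], apply (2.1) to $v=(W-1)Ef$. Since $Ef\perp\mathcal F_1$, for small $c_0>0$ we get
$$\int(W-1)|Ef|^2=(v',Ef)\le\frac12\int W|Ef|^2 .$$
Hence $\|Ef\|_{L^2(\vartheta=1)}\le Ce^{-c\sqrt n}\|Ef\|$.

Take a cutoff $\chi\in C_c^\infty(\mathcal N)$ equal to one near the closure of $\{\vartheta<1\}$, and put $Rf=(1-\Pi_2)\chi\Pi_1f$. By (2.1) with $c_0=0$, $Rf$ is a bounded linear function of $Ef|_{\operatorname{supp}\nabla\chi}$. Near that set $BEf=0$. Interior estimates therefore bound its local $H^3$ norm by a power of $n$ times $e^{-c\sqrt n}\|Ef\|$.

Give $L^2(U)$ the norm $\|Ef\|$. The local embedding $H^3\subset L^2$ is of trace class, so $R$ has trace norm $\|R\|_1=O(e^{-c'\sqrt n})$. Moreover,
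$$\|f-\Pi_2f\|^2\le\|f-\Pi_2\chi\Pi_1f\|^2=\|\chi Ef+Rf\|^2 .$$
The quadratic form of $S_k=1-1_U\Pi_k1_U$ is $\|f-\Pi_kf\|^2$. Thus $\log\det S_2-\log\det S_1\le2\|R\|_1+\|R\|_1^2$. Exchanging the two spaces finishes the proof. ∎

The proof is unchanged if the weight in (1.1) is set to zero on other holes away from $\mathcal N$. Successive conditioning then gives the additivity in Remark 1.4.

From now on we write $Q$ for $\tilde Q$, and $d\mu=q\,d^2z/\pi$ on all of $\mathbb C$.

## 3. Proof of Theorem 1.1: an exact formula for smooth holes

Let $V\ni0$ be a smooth Jordan domain, and define $u,\sigma$ by (1.3) for $V$. Put
$$\rho=2\pi\sigma|\varphi'|,\qquad\bar\rho=\langle\rho\rangle=\mu(V).$$
Let $\Psi$ be holomorphic in $V$ with real part $Q+u$. Extend $\operatorname{Im}\Psi$ to a real function $\chi\in C_c^\infty(\mathbb C)$, and set $b=\bar\partial(Q+i\chi)$. Then
$$b=-\bar\partial u\ \text{ in }V,\qquad b=2\pi\sigma\nu\ \text{ on }\partial V.\tag{3.1}$$

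### 3.1. The extremal problems

Let $\varpi=\operatorname{Im}(\partial Q\,dz)$, so that $d\varpi=2q\,d^2z$. The covariant derivative $\nabla^n=d+in\varpi$ has components $B$ and $A=\bar\partial-\frac n2\bar\partial Q=-B^*$. We have
$$H:=A^*A=AA^*+nq=-\tfrac14(\nabla^n)^2+\tfrac n2q .$$
Let $\mathcal X=\{v\in L^2:Av\in L^2\}$, with norm $\|Av\|$. Then $A:\mathcal X\to\mathcal F^\perp$ is unitary. Since $H\ge cn$, Agmon's estimate gives
$$\|e^{c|z|}v\|+\|e^{c|z|}Av\|\le C\|Av\|\quad\text{if }Hv=0\text{ outside a fixed disk},\tag{3.2}$$
locally uniformly in $n>0$.

Let $\mathcal V_0=\{v\in\mathcal X:Av=0\text{ in }V\}$. On $V$, such a function has the form $(g\circ\varphi^{-1})e^{n(Q-\Psi)/2}$ with $g$ holomorphic in $\mathbb D$. Let $\mathcal V_j$ be the subspace where $g=O(w^j)$, and define
$$\mathcal E(v)=\frac1\pi\|Av\|^2,\qquad m_j(n)=\min\{\mathcal E(v):v\in\mathcal V_j,\ g=w^j+O(w^{j+1})\}.$$
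Let $v_j$ be the positive multiple of the minimizer with $\|Av_j\|=1$. The $v_j$ form an orthonormal basis of $\mathcal V_0\ominus\mathcal X_\Omega$, where $\mathcal X_\Omega=\{v\in\mathcal X:v=0\text{ in }V\}$.

The form $J=\operatorname{Im}(\bar v\nabla^nv)$ satisfies $\frac12dJ=(|Bv|^2-|Av|^2+nq|v|^2)\,d^2z$. Along $\partial V$ we have $v=ge^{-in\chi/2}$ and $\varpi-\frac12d\chi=\rho\,d\theta$. Stokes' theorem in $\Omega$ gives, for $v\in\mathcal V_0$,
$$\mathcal E(v)=\sum_{k\ge0}k|\hat g(k)|^2+n\langle\rho|g|^2\rangle+\frac1\pi\int_\Omega\big(|Bv|^2+nq|v|^2\big).\tag{3.3}$$

Put $a_j=j+n\rho$, and let $g_j$ be the outer function with $|g_j|^2=1/a_j$ and $g_j(0)>0$. We use the following regularity condition, with a constant $M$.

**(R)** There is a 1-Lipschitz function $r:\partial V\to(0,M]$ such that $|\kappa|\le M/(2r)$ and the collar $\{z+y\nu:0<y<r(z)/M\}$ is embedded in $\Omega$. With $\delta=r/|\varphi'|$,
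$$\big|\partial_\theta\log|\varphi'|\big|+|\partial_\theta\log g_j|\le M/\delta,\qquad a_j\delta\ge(1+nr^2)/M .$$

**Lemma 3.1.** *Assume (R) for a given $j$, and put*
$$X_j=\sum_kk|\hat g_j(k)|^2+n\Big\langle\frac{q|\varphi'|^2}{a_j^2}\Big\rangle,\qquad\varepsilon_j=\big\langle(a_j\delta)^{-2}\big\rangle .$$
*Then $X_j\lesssim\varepsilon_j^{1/2}$ and $\log m_j=\langle\log a_j\rangle+X_j+O(\varepsilon_j)$. The constants depend only on $M$ and $Q$.*

*Proof.* By (R), $X_j\lesssim\langle(a_j\delta)^{-1}\rangle\le\varepsilon_j^{1/2}\lesssim1$.

Let $k=a_j/|\varphi'|$, so that $kr=a_j\delta$ and $n/k\lesssim1/r$. Use coordinates $(s,y)$ in the collar. Extend the boundary function $w^je^{-in\chi/2}$ by parallel transport along normals to a unimodular function $\omega$. Then $\nabla_y^n\omega=0$ and $\nabla_s^n\omega=i(k+O(ny))\omega$.

Define $v^0\in\mathcal V_j$ by taking $g=w^jg_j$ in $V$, and
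$$v^0=\omega\,g_j(s)\,e^{-k(s)y}\,\vartheta(My/r)\quad\text{in }\Omega,$$
where $\vartheta$ is a cutoff equal to one near $0$ and zero on $[1,\infty)$. In the collar,
$$A=\frac\nu2\Big(\nabla^n_y+\frac i{1+\kappa y}\nabla^n_s\Big),\qquad B=\frac{\bar\nu}2\Big(\nabla^n_y-\frac i{1+\kappa y}\nabla^n_s\Big).$$
Since $|\partial_s\log g_j|+|\partial_s\log k|\lesssim1/r$, we obtain
$$|Bv^0|+|Av^0+k\nu v^0|\lesssim r^{-1}a_j^{-1/2}e^{-ky/2}.\tag{3.4}$$
The right side has squared $L^2$ norm $O(\varepsilon_j)$. Integration in $y$ gives
$$\frac n\pi\int_\Omega q|v^0|^2=n\Big\langle\frac{q|\varphi'|^2}{a_j^2}\Big(1+O\Big(\frac1{a_j\delta}\Big)\Big)\Big\rangle .$$
Hence (3.3) yields $\mathcal E(v^0)=1+X_j+O(\varepsilon_j)$.

Now let $v\in\mathcal V_{j+1}$, with $g=w^jf$ and $f(0)=0$. We estimate the polarized form $\mathcal E(v,v^0)$ using (3.3). Its first two terms add up to $\langle f/g_j\rangle+\langle f\,\overline{wg_j'}\rangle$. The first mean vanishes. The second is $O(\varepsilon_j^{1/2}\mathcal E(v)^{1/2})$, because $\langle a_j|f|^2\rangle\le\mathcal E(v)$. The term containing $B$ has the same bound by (3.4).

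For the last term, integration along normals gives
$$\iint k^2e^{-ky}|v|^2\,dy\,ds\lesssim\int_{\partial V}k|v|^2ds+\int_\Omega|\nabla^nv|^2\lesssim\mathcal E(v).$$
As $n/k\lesssim1/r$, the Cauchy–Schwarz inequality gives the same bound once more.

The projection of $v^0$ on $\mathcal V_{j+1}$ therefore has energy $O(\varepsilon_j)$. Consequently
$$g_j(0)^2m_j=1+X_j+O(\varepsilon_j),\qquad\mathcal E(\sqrt\pi v_j-v^0)\lesssim\varepsilon_j.\tag{3.5}$$
Also $g_j(0)^2m_j\ge1$, because $\langle a_j|f|^2\rangle\ge|f(0)/g_j(0)|^2$ for every $f$ in the Hardy space. Since $g_j(0)^2=e^{-\langle\log a_j\rangle}$, taking logarithms proves the lemma. ∎

For a fixed $V$ and $0<n\le n_1$, condition (R) holds for all $j\ge1$ with $r=1$ and a single $M$. In that case $X_j$ and $\varepsilon_j$ are $O(j^{-2})$, so
$$\log(m_j/j)=n\bar\rho/j+O(j^{-2}).\tag{3.6}$$
We may thus define
$$\mathcal D(n)=\lim_{J\to\infty}\Big(\sum_{j=0}^{J-1}\log m_j(n)-\log\Gamma(J)-n\bar\rho\log J\Big).$$

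**Lemma 3.2.** *If (R) holds for all $j\ge0$, then*
$$\mathcal D(n)=-\langle\log\Gamma(n\rho)\rangle+\frac14\|\log\rho\|_{1/2}^2+\Big\langle\frac{q|\varphi'|^2}\rho\Big\rangle+O\Big(1+\Big\langle\frac1{n\rho\delta^2}\Big\rangle\Big).$$

*Proof.* We sum Lemma 3.1. The terms $\langle\log a_j\rangle$ produce the Gamma function, and $\sum_j\varepsilon_j\le\varepsilon_0+\langle(n\rho\delta^2)^{-1}\rangle$.

Put $a=x+n\rho$. Since $\sum_kk|\hat g_j(k)|^2=\langle|g_j|^2\operatorname{Re}(wg_j'/g_j)\rangle$, the number $X_j$ is the value at $x=j$ of
$$X(x)=-\tfrac12(a^{-1},\log a)_{1/2}+n\langle q|\varphi'|^2a^{-2}\rangle=-\partial_x\Big(\tfrac14\|\log a\|_{1/2}^2+n\langle q|\varphi'|^2a^{-1}\rangle\Big).$$
Douglas' double integral formula for $(\cdot,\cdot)_{1/2}$ shows that $X$ is decreasing. Hence $\sum_jX_j=\int_0^\infty X\,dx+O(X_0)$, and $X_0=O(1)$. ∎

### 3.2. Differentiation with respect to $n$

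In this subsection $V$ is fixed, and estimates are locally uniform in $n>0$. Let $d(z)=\operatorname{dist}(z,V)$, and for $\epsilon\ge0$ put
$$t_\epsilon(v)=\operatorname{Re}\int_{d>\epsilon}b\,v\,\overline{Av}\,d^2z .$$

**Lemma 3.3.** *The function $\log m_j$ is locally Lipschitz in $n$, with derivative $-t_0(v_j)$ almost everywhere. Uniformly in $\epsilon\ge0$,*
$$-t_\epsilon(v_j)=j^{-1}\big\langle\rho\,e^{-2j\epsilon/|\varphi'|}\big\rangle+O(j^{-3/2}).\tag{3.7}$$

*Proof.* Keep the function $g$ of $v_j$, and multiply $v_j$ by $e^{-i(n'-n)\chi/2}$ in $\Omega$. This gives a competitor at parameter $n'$, so
$$m_j(n')\le m_j(n)\,\big\|Av_j-\tfrac12(n'-n)bv_j\big\|_{L^2(\Omega)}^2 .$$
Together with (3.2), this proves the first claim.

By (3.1) and (3.4), $-t_\epsilon(v^0)/\pi$ equals the main term in (3.7) up to $O(j^{-2})$. Let $e=\sqrt\pi v_j-v^0$. By (3.5) and (3.2), $\|Ae\|+\|be\|\lesssim1/j$. Also $\|bv^0\|_{L^2(\Omega)}\lesssim1/j$. The only remaining term is bounded by the trace inequality on parallel curves:
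$$\int_\Omega|be||Av^0|\lesssim j^{1/2}\iint|e|e^{-cjy}dy\,ds\lesssim j^{-1/2}\|Ae\|\lesssim j^{-3/2}.\qquad∎$$

Let $h_\tau$ be the kernel of $e^{-\tau H}$, and let $h_\tau^\Omega$ be its Dirichlet counterpart in $\Omega$, extended by zero. Define
$$\Theta(\tau,n)=\int_{\mathbb C}(h_\tau-h_\tau^\Omega)(z,z)\,d^2z,$$
$$\mathcal L(n)=\int_0^\infty\Big(\Theta(\tau,n)-\Theta(\tau,1)+\frac{n-1}2\bar\rho e^{-\tau}\Big)\frac{d\tau}\tau .$$

Let $\beta$ be the Brownian bridge from $0$ to $0$ in unit time, with generator $\Delta/4$, and let $K$ be its range. The Feynman–Kac–Itô formula reads
$$\Theta(\tau,n)=\frac1{\pi\tau}\,\mathbb E\int e^{-n\tau\xi}\,1\{(z+\sqrt\tau K)\cap\overline V\ne\emptyset\}\,d^2z,\tag{3.8}$$
$$\xi=\frac12\int_0^1q(z+\sqrt\tau\beta_t)\,dt+\frac i\tau\oint_{z+\sqrt\tau\beta}\varpi .$$
Here $\operatorname{Re}\xi\ge c>0$. Taylor expansion of $q$ and $\varpi$ gives, in every $L^p$ and uniformly in $z$,
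$$\xi=q(z)\xi_0+\sqrt\tau\,\xi_1(z)+O(\tau).\tag{3.9}$$
The term $\xi_1$ is odd in $\beta$. The variable $\xi_0$ is rotation-invariant and has real part $\frac12$. By Lévy's area formula, $\mathbb Ee^{-x\xi_0}=x/(e^x-1)$.

**Proposition 3.4.** *For every $n>0$,*
$$\log\tilde{\mathcal P}_n(V)=C_1(V)n^2+n\langle\rho\log|\varphi'|\rangle+\mathcal D(n)+\mathcal L(n)-\frac{I(V)}{12}+c_V .$$
*The constant $c_V$ is independent of $n$. If $D(0,r_0)\subset V\subset D(0,R_0)$, then $|c_V|$ is bounded in terms of $Q,r_0,R_0$ and the length of $\partial V$.*

*Proof. Step 1: the derivative as a series.* Let $f_i$ be an orthonormal basis of $\mathcal F$ with $\Pi1_Vf_i=\lambda_if_i$, where $0<\lambda_i<1$. The weight is Gaussian outside a compact set. Hence $\Pi(z,z')$ has Gaussian decay in $z$ for bounded $z'$, and by min-max the $\lambda_i$ decay faster than exponentially.

The variational formula for the Bergman kernel gives $\partial_n\Pi=\Pi Q\Pi-\frac12(Q\Pi+\Pi Q)$. Therefore
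$$\partial_n\log\tilde{\mathcal P}_n=\sum_i\Big(\int_VQ|f_i|^2-\frac{\lambda_i}{1-\lambda_i}\int_\Omega Q|f_i|^2\Big).$$

Define $x_i\in\mathcal X$ by $Ax_i=(1_V-\lambda_i)f_i/\sqrt{\lambda_i(1-\lambda_i)}$. The locally Lipschitz function $a=Q+u1_V+i\chi$ satisfies $\bar\partial a=b1_\Omega$. Taking the real part of $(A(ax_i),f_i)=0$ gives
$$\int_V(Q+u)|f_i|^2=\frac{\lambda_i}{1-\lambda_i}\int_\Omega Q|f_i|^2+t_0(x_i).$$
Thus
$$\partial_n\log\tilde{\mathcal P}_n=-\int_Vu\,\Pi(z,z)\,d^2z+\lim_{\epsilon\to0}\sum_it_\epsilon(x_i).\tag{3.10}$$
To justify the limit, note that $f_i=\lambda_i^{-1}\Pi1_Vf_i$ implies $\|(1+|z|)^2f_i\|\lesssim\lambda_i^{-1/2}$. It follows that $|t_\epsilon(x_i)|\lesssim\lambda_i^{1/2}\|(1+|z|)f_i\|\lesssim\lambda_i^{1/4}$, which is summable.

*Step 2: completeness.* The $x_i$ are orthonormal. They are orthogonal to $\mathcal V_0$ and to $\mathcal X_V=\{v:Av=0\text{ in }\Omega\}$. If $v$ is orthogonal to every $x_i$, then $1_VAv$ and $1_\Omega Av$ both lie in $\mathcal F^\perp$. Hence
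$$\mathcal X=\mathcal X_\Omega\oplus\overline{\operatorname{span}}\{v_j\}\oplus\overline{\operatorname{span}}\{x_i\}\oplus\mathcal X_V .$$
An element $v\in\mathcal X_V$ vanishes in $\Omega$, since $ve^{-nQ/2}$ is holomorphic there and decays faster than every power.

For a kernel $G$, write $G^\sharp(z)=\overline A_{z'}G(z,z')|_{z'=z}$, where $\overline A=\partial-\frac n2\partial Q$. The reproducing kernels of $\mathcal X$ and $\mathcal X_\Omega$ are the Green functions of $H$ in $\mathbb C$ and in $\Omega$. So, in $\Omega$,
$$\sum_ix_i\overline{Ax_i}+\sum_jv_j\overline{Av_j}=\int_0^\infty(h_\tau-h^\Omega_\tau)^\sharp\,d\tau .$$
The $x_i$ and $v_j$ solve $Hv=0$ in $\Omega$. By interior estimates and (3.2), the sums converge absolutely and decay exponentially on $\{d>\epsilon\}$. Therefore
$$\sum_it_\epsilon(x_i)=\int_0^\infty s_\epsilon(\tau)\,d\tau-\sum_jt_\epsilon(v_j),\qquad s_\epsilon=\operatorname{Re}\int_{d>\epsilon}b\,(h_\tau-h_\tau^\Omega)^\sharp.\tag{3.11}$$

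*Step 3: the limit $\epsilon\to0$.* The leading term of the boundary parametrix for the heat equation [12] is the reflected Gaussian. For $\tau\le1$ it gives
$$(h_\tau-h_\tau^\Omega)^\sharp=-\frac{2d\,\bar\nu}{\pi\tau^2}e^{-4d^2/\tau}+O\big(\tau^{-1}e^{-cd^2/\tau}\big).$$
For $\tau\ge1$, the Feynman–Kac bound and parabolic regularity give $O(e^{-c(\tau+|z|)})$. By (3.1), the functions $s_\epsilon+\frac{\bar\rho}{2\tau}e^{-\tau-4\epsilon^2/\tau}$ thus have an integrable majorant.

Let $\gamma$ be Euler's constant. Since $\int_0^\infty e^{-\tau-4\epsilon^2/\tau}\frac{d\tau}{2\tau}=-\log(2\epsilon)-\gamma+o(1)$, we get
$$\int_0^\infty s_\epsilon\,d\tau=\int_0^\infty\Big(s_0+\frac{\bar\rho e^{-\tau}}{2\tau}\Big)d\tau+\bar\rho\big(\log(2\epsilon)+\gamma\big)+o(1).$$
Lemma 3.3 and dominated convergence give
$$-\sum_jt_\epsilon(v_j)=\mathcal D'(n)+\langle\rho\log|\varphi'|\rangle-\bar\rho\big(\log(2\epsilon)+\gamma\big)+o(1).$$
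The divergent terms cancel in (3.11).

*Step 4: identification of $s_0$.* After conjugation by $e^{in\chi/2}$, the operator $A$ becomes $\bar\partial-\frac n2b$. On a bounded domain $O$ with Dirichlet conditions, first-order perturbation theory then gives
$$\partial_n\operatorname{Tr}e^{-\tau H_O}=\tau\operatorname{Re}\int_Ob\,(h_\tau^O)^\sharp.$$
Apply this to $D(0,R)$ and to $D(0,R)\cap\Omega$, subtract, and let $R\to\infty$. The difference of the two kernels has Gaussian decay away from $V$, so
$$s_0=\tau^{-1}\partial_n\Theta-\operatorname{Re}\int_Vb\,h_\tau^\sharp .$$

The identity $\bar\partial(v\overline{Av})=|Av|^2-v\overline{Hv}$ implies
$$\bar\partial h_\tau^\sharp=-\partial_\tau\big(e^{-\tau AA^*}-e^{-\tau H}\big)(z,z).$$
The kernel in parentheses tends to $nq/\pi$ as $\tau\to0$, and to $\Pi(z,z)$ as $\tau\to\infty$. Using (3.1) and integrating by parts,
$$\int_0^\infty\!\!\int_Vb\,h_\tau^\sharp\,d^2z\,d\tau=\int_Vu\Big(\frac{nq}\pi-\Pi(z,z)\Big)d^2z .$$
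Inserting all this in (3.10), we obtain for almost every $n$
$$\partial_n\log\tilde{\mathcal P}_n=-n\int_Vu\,d\mu+\langle\rho\log|\varphi'|\rangle+\mathcal D'(n)+\mathcal L'(n).$$
Integration proves the formula with some constant $c_V$.

*Step 5: the constant.* Let $n\to0$. The expected number of points in $V$ tends to zero, so $\tilde{\mathcal P}_n\to1$. Writing $v=Ge^{nQ/2}$, we have
$$\pi e^{n\operatorname{Re}\Psi(0)}m_j(n)=\inf\int|\bar\partial G|^2e^{nQ}.\tag{3.12}$$
The infimum is over compactly supported $G\in H^1$, holomorphic in $V$, with $G\circ\varphi=w^j+O(w^{j+1})$. As $Q$ is bounded below, $m_j(n)$ converges to the unweighted quantity $m_j(0)$.

On $V$ we have $G'=T\bar\partial G$. Compact support is no restriction on the unweighted infimum, since logarithmic cutoffs have arbitrarily small Dirichlet energy. The infimum for prescribed $G|_V$ is therefore $((TT^*)^{-1}G',G')$.

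Use the orthonormal basis corresponding to $G\circ\varphi=w^k/\sqrt{\pi k}$. By Schur's formula, $m_j(0)/j$ is the ratio of the determinants of the compressions of $(TT^*)^{-1}$ to $k\ge j$ and to $k>j$. Lemma 2.1 and (3.6) now give $\mathcal D(n)-\log m_0(n)\to I(V)/12$. Hence
$$c_V=-\lim_{n\to0}\big(\log m_0(n)+\mathcal L(n)\big).$$

We compare this with the same limit for the disk $D(0,R_0)$. For $j=0$, the infimum in (3.12) increases with $V$. For a centered disk it is asymptotic to $\pi/\log(1/n)$, by radial minimization and the boundedness of $Q-C|z|^2$. So the terms $\log m_0$ for the two domains differ by $o(1)$.

By (3.8) and (3.9), the part $\tau\le1$ of $\mathcal L(n)$ is bounded for $n\le1$, with the stated uniformity. On $\tau\ge1$, the two integrals differ by at most a constant plus twice the Brownian loop measure of the loops of duration at least one that hit $D(0,R_0)$ and avoid $D(0,r_0)$.

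This measure is finite. That is clear for the loops staying in $D(0,2R_0)$. Inversion preserves the loop measure [16], and it sends the other loops to loops in a bounded set with diameter bounded below, which have finite measure. ∎

## 4. Proof of Theorem 1.1: the corners

### 4.1. Rounding

Near $p_i$, choose Cartesian coordinates centered at $p_i$ in which $U=\{y<f(x)\}$. Here $f$ is $L$-Lipschitz and smooth on each side of $0$. For small $\ell_i>0$, replace $f$ by
$$f^\pm=f+\vartheta(x/\ell_i)(\pm L\ell_i-f),$$
where $0\le\vartheta\le1$ is smooth, supported in $[-1,1]$ and equal to one near $0$. We obtain smooth domains $V^-\subset U\subset V^+$.

Below, $V$ denotes either domain, and all constants are uniform in the $\ell_i$. Put $r(z)=\min_i(|z-p_i|+\ell_i)$, or $r=1$ if $N=0$. Near each $z\in\partial V$, the boundary is uniformly smooth on the scale $r(z)$.

Let $w_i$ and $\delta_i$ be the midpoint and the length of the preimage under $\varphi$ of the $i$th modified arc. Near $w_i$ we write
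$$\alpha=\alpha_i,\qquad t=|w-w_i|+\delta_i,\qquad\mathfrak e=t^\eta+(\delta_i/t)^\eta,$$
with $\eta>0$ small and fixed. Note that $\int_{\delta_i}^1\mathfrak e\,dt/t=O(1)$.

**Lemma 4.1.** *We have $\delta_i^{\alpha}\asymp\ell_i$. There are $\Lambda_i\asymp1$ such that, in a fixed neighborhood of $w_i$ in $\overline{\mathbb D}$,*
$$r\circ\varphi\asymp t^\alpha,\qquad|\varphi'|\asymp t^{\alpha-1},\qquad|\varphi'|=\Lambda_it^{\alpha-1}(1+O(\mathfrak e)),$$
$$t\,|\varphi''/\varphi'|=|1-\alpha|+O(\mathfrak e),\qquad|\partial^k\log\varphi'|\lesssim t^{-k}\quad(k\ge1).$$
*Away from the $w_i$, the function $\log|\varphi'|$ and its derivatives are bounded. The same holds for $\psi$, with $2-\alpha$ in place of $\alpha$ and with its own $w_i,\delta_i$.*

*Proof.* The domains $V$ are uniformly Lipschitz. Hence $\varphi$ and $\varphi^{-1}$ are uniformly Hölder and quasisymmetric [19], and the $w_i$ stay apart.

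Near $\partial V$, apply the Schauder estimates and Hopf's lemma to $\log|\varphi^{-1}|$ on the scale $r$. In the interior, apply Koebe's theorem. This gives
$$|\partial^k\log(\varphi^{-1})'|\lesssim r^{-k}\quad\text{in }V.\tag{4.1}$$

The Schwarz–Christoffel formula for a smooth curve is
$$\log\varphi'(w)=\log\varphi'(0)-\frac1\pi\int_{\partial V}\log\big(1-w\overline{\varphi^{-1}(z)}\big)\,\kappa\,ds .$$
Off the modified arcs, $\kappa$ is bounded. The pullback of that part of $|\kappa|ds$ gives each circular arc a mass bounded by a power of its length. Its contribution is therefore uniformly Hölder in $\overline{\mathbb D}$.

On the $i$th modified arc, $\kappa\,ds$ has bounded total variation and total mass $\pi(1-\alpha)+O(\ell_i)$. For $|w-w_i|\ge2\delta_i$, it contributes
$$(\alpha-1)\log(1-w\bar w_i)+O\big(\delta_i/t+\ell_i|\log t|\big).$$
Since $\ell_i$ is bounded by a power of $\delta_i$, in this range
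$$\log\varphi'=\text{const}+(\alpha-1)\log(1-w\bar w_i)+O(\mathfrak e).\tag{4.2}$$

On $|w-w_i|\le2\delta_i$, quasisymmetry and (4.1) show that $|\varphi'|$ is constant up to bounded factors. This gives $|\varphi'|\asymp t^{\alpha-1}$. Integration and quasisymmetry then give $\ell_i\asymp\delta_i^\alpha$ and $r\circ\varphi\asymp t^\alpha$.

The derivative bounds follow from (4.1). Interpolating them with (4.2), and decreasing $\eta$, gives the estimate for $\varphi''/\varphi'$. For $\psi$, use the exterior Schwarz–Christoffel formula, in which the integral has the opposite sign. ∎

**Lemma 4.2.** *We have $\rho\gtrsim1$ everywhere, and $\rho$ is uniformly smooth away from the $w_i$. Near $w_i$, we have $|\partial_\theta^k\rho|\lesssim\rho t^{-k}$ and*
$$\rho=\begin{cases}q(p_i)\Lambda_i^2\,\dfrac{\tan\pi\alpha}\alpha\,t^{2\alpha-1}(1+O(\mathfrak e))\asymp t^{2\alpha-1},&\alpha<\frac12,\\[2mm]\dfrac4\pi q(p_i)\Lambda_i^2\log\dfrac1t+O(1),&\alpha=\frac12,\\[2mm]\rho(w_i)+O(\mathfrak e)\asymp1,&\alpha>\frac12.\end{cases}$$
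*The error terms may be differentiated once, at the cost of a factor $1/t$.*

*Proof.* With the Poisson kernel $P=(1-|w|^2)/|w-e^{i\theta}|^2$, the balayage density is
$$\rho(\theta)=\frac1\pi\int_{\mathbb D}P\,(q\circ\varphi)|\varphi'|^2\,d^2w .$$
Insert Lemma 4.1, taking $\eta$ smaller than every $\alpha_i$ and every nonzero $|1-2\alpha_i|$.

For $\alpha<\frac12$, rescale by $t$ and use
$$\frac1\pi\int_{\operatorname{Im}w>0}\frac{2\operatorname{Im}w}{|w-1|^2}|w|^{2\alpha-2}d^2w=\frac2{\sin2\pi\alpha}\int_0^\pi\sin(2\alpha x)\,dx=\frac{\tan\pi\alpha}\alpha .$$
This integral still converges when the exponent is changed by $\pm\eta$, which gives the error term.

For $\alpha=\frac12$, the region $|w-w_i|\lesssim t$ and the error $O(\mathfrak e)$ contribute $O(1)$. The rest gives the logarithm, with the factor $\frac1\pi\int_0^\pi2\sin x\,dx=\frac4\pi$. For $\alpha>\frac12$, the integral is bounded.

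To differentiate, split the integral smoothly at distance $ct$ from $e^{i\theta}$. In the far part, differentiate $P$. In the near part, rotate the variable and differentiate the density. This yields
$$|\partial_\theta^k\rho|\lesssim\int_{\mathbb D}\frac{P\,|\varphi'|^2}{(|w-e^{i\theta}|+t)^k}\,d^2w .$$
In particular $|\partial_\theta^k\rho|\lesssim\rho t^{-k}$. The same bound gives $t|\rho'|\lesssim1$ for $\alpha=\frac12$, and $t|\rho'|\lesssim t^\eta$ for $\alpha>\frac12$. For $\alpha<\frac12$, the differentiated error follows by interpolation. ∎

Let $M_i(r)$ equal $r^2$, $r^2\log(1/r)$ or $r^{1/\alpha_i}$ in the three respective cases. The two lemmas give
$$\sigma\asymp M_i(r)/r\quad\text{near }p_i.\tag{4.3}$$
Letting the $\ell_i$ tend to zero gives the same estimate for $U$, with $r=|z-p_i|$, in agreement with [10].

We now fix
$$\ell_i=\begin{cases}n^{-1/2},&\alpha_i<\frac12,\\(n\log n)^{-1/2},&\alpha_i=\frac12,\\n^{-\alpha_i},&\alpha_i>\frac12.\end{cases}$$
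Then $nM_i(\ell_i)\asymp1$ and $\ell:=\max_i\ell_i\le n^{-1/2}$.

**Lemma 4.3.** *Condition (R) holds for all $j\ge0$, with $M$ independent of $n$, and $\langle(n\rho\delta^2)^{-1}\rangle=O(1)$. Up to errors $O(1)$,*
$$\begin{aligned}
\frac{I(V)}{12}&=\sum_i\frac{(1-\alpha_i)^2}{6\alpha_i(2-\alpha_i)}\log\frac1{\ell_i},\\
\Big\langle\frac{q|\varphi'|^2}\rho\Big\rangle&=\sum_{\alpha_i<1/2}\frac{\cot\pi\alpha_i}{2\pi}\log n+\sum_{\alpha_i=1/2}\frac14\log\log n,\\
\frac14\|\log\rho\|_{1/2}^2&=\sum_{\alpha_i<1/2}\frac{(1-2\alpha_i)^2}{16\alpha_i}\log n .
\end{aligned}$$

*Proof.* Near $w_i$ we have $\delta\asymp t$ and $n\rho\delta\asymp nM_i(r)\gtrsim nr^2+(t/\delta_i)^\eta$. This gives the last inequality in (R) and the bound on $\langle(n\rho\delta^2)^{-1}\rangle$.

It remains, for (R), to bound $\partial_\theta\log g_j$. By Lemma 4.2, $|\partial_\theta^k\log a_j|\lesssim\delta^{-k}$ for $k=1,2$. The derivative of the conjugate function of $\log a_j$ is a constant multiple of
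$$\mathrm{p.v.}\int\frac{\log a_j(\theta)-\log a_j(\theta')}{|e^{i\theta}-e^{i\theta'}|^2}\,d\theta' .$$
The range $|\theta-\theta'|<c\delta$ contributes $O(1/\delta)$, by the bound on the second derivative. Elsewhere the numerator is at most $|\log\rho(\theta)-\log\rho(\theta')|$. This is $O(1+|\log(\delta(\theta)/\delta(\theta'))|)$ when both points are near the same $w_i$, and $O(1+|\log\delta(\theta)|+|\log\delta(\theta')|)$ in general. The remaining range thus also contributes $O(1/\delta)$, and (R) follows.

By Lemma 4.1, each corner contributes $(1-\alpha)^2\alpha^{-1}\log(1/\ell_i)$ to the first term of $I(V)$. It contributes $(1-\alpha)^2(2-\alpha)^{-1}\log(1/\ell_i)$ to the second. This proves the first formula.

In the three cases, $q|\varphi'|^2/\rho$ equals respectively
$$\frac{\alpha\cot\pi\alpha+O(\mathfrak e)}t,\qquad\frac\pi{4t\log(1/t)}\Big(1+O\Big(\mathfrak e+\frac1{\log(1/t)}\Big)\Big),\qquad O(t^{2\alpha-2}).$$
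Integrating on both sides of $w_i$ proves the second formula.

For the third, put $L_i=\log|1-(1-\delta_i)w\bar w_i|$ and write $\log\rho=\sum_{\alpha_i<1/2}(2\alpha_i-1)L_i+f$. Near $w_i$, consider $t|f'|$ and the difference of the values of $f$ at two points symmetric about $w_i$. By Lemma 4.2 both are $O(\mathfrak e)$, or $O(1/\log(1/t))$ at a right angle. Interpolating along the arcs $|w-w_i|=\text{const}$ extends $f$ to $\mathbb D$ with bounded Dirichlet integral. So $\|f\|_{1/2}=O(1)$.

The product $(f,L_i)_{1/2}$ is half the difference of the values of the Poisson integral of $f$ at $0$ and at $(1-\delta_i)w_i$. It is bounded, because $f$ is bounded in $L^1$ and bounded near $w_i$. Finally, $(L_i,L_k)_{1/2}=O(1)$ for $i\ne k$, and
$$\|L_i\|_{1/2}^2=\tfrac12\log(1/\delta_i)+O(1)=\frac{\log n}{4\alpha_i}+O(1).\qquad∎$$

### 4.2. The loop integral

We need a Steiner-type formula.

**Lemma 4.4.** *Let $K\ni0$ be compact, let $R=\max_K|\zeta|$, and let $\omega\in C^1(\mathbb C)$. Then*
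$$\begin{aligned}\int_\Omega\omega\,1\{(z+K)\cap\overline V\ne\emptyset\}\,d^2z={}&\int_{\partial U}\omega\max_{\zeta\in K}(-\zeta\cdot\nu)\,ds+\omega(0)\,c_U(K)\\&+O\big(\|\omega\|_\infty(\ell R+R^{5/2})+\|\nabla\omega\|_\infty R(R+\ell)\big).\end{aligned}$$
*Here $c_U(K)=O(R^2)$ depends only on $U$ and $K$, and is homogeneous of degree two in $K$. The formula also holds for $V=U$, with $\ell=0$.*

*Proof.* We may assume that $R$ is small. Take a partition of unity by functions $\chi$ that are constant near the corners and supported in charts where $U=\{y<f(x)\}$. For $U$, the region of integration is
$$f(x)<y\le F(x):=\max_{(x',y')\in K}\big(f(x+x')-y'\big).$$
Rounding changes $F-f$ by $O(\min(\ell,R))$ on an interval of length $O(\ell+R)$. Its effect is within the stated error, so it suffices to treat $U$.

Let $\Phi(\lambda)=\max_K(\lambda x'-y')$. This function is convex and $R$-Lipschitz; we use its right derivative. When $x$ is at distance more than $R$ from a corner, Taylor's formula gives
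$$F-f=\max_K\big(f'x'-y'+\tfrac12f''x'^2\big)+O(R^3).$$
The quadratic term has Lipschitz constant $O(R)$. A maximizing $x'$ therefore lies between $\Phi'(f'-CR)$ and $\Phi'(f'+CR)$. With $o(\lambda)=\Phi'(\lambda+CR)-\Phi'(\lambda-CR)$, we obtain
$$F-f=\Phi(f')+\tfrac12f''\Phi'(f')^2+O\big(R^3+R|f''|\,o(f')\big).$$

The last error has integral $O(R^{5/2})$. Where $|f''|\le R^{1/2}$, this follows from $o\le2R$. The remaining set is covered by $O(R^{-1/2})$ intervals on which $f'$ is monotone. On each of them, $\int|f''|o(f')\,dx\le\int o(\lambda)\,d\lambda=O(R^2)$.

Within distance $R$ of a corner, replacing $f$ by its piecewise linear tangent function changes $F-f-\Phi(f')$ by $O(R^2)$. For the tangent function, the integral of $F-f-\Phi(f')$ is homogeneous of degree two in $K$.

It remains to insert these expansions in
$$\int_f^F\chi\,dy=\chi\,(F-f)+\tfrac12\chi_y(F-f)^2+O(R^3).$$
In the terms of second order, $\omega$ may be replaced by $\omega(0)$ at the cost of $O(\|\nabla\omega\|_\infty R^2)$. ∎

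**Lemma 4.5.** *There is an absolute constant $c_*$ such that*
$$\mathcal L(n)=\frac n2\int_V\log\frac{nq}{2\pi}\,d\mu+c_*\sqrt n\int_{\partial U}\sqrt q\,ds+\Big(-\frac16+\sum_i\frac{(1-\alpha_i)^2}{24(2-\alpha_i)}\Big)\log n+O(1).$$

*Proof.* We first replace $\xi$ by $q(z)\xi_0$ in (3.8). For $z\in V$, the term linear in $\xi_1$ has mean zero. For $z\in\Omega$, the change in $\xi$ is $O(\sqrt\tau)$, and the square root of the hitting probability has integral $O(\sqrt\tau+\tau)$. So $\Theta(\tau,n)$ changes by $O(n\tau e^{-cn\tau})$ for $n\ge1$, and $\mathcal L(n)$ changes by $O(1)$.

Let $f(x)=x/(e^x-1)$. The part $z\in V$, together with the counterterm in $\mathcal L$, has $n$-derivative
$$\int_V\int_0^\infty\Big(f'(nq\tau)+\frac{e^{-\tau}}2\Big)\frac{d\tau}\tau\,d\mu=\frac12\int_V\Big(1+\log\frac{nq}{2\pi}\Big)d\mu .$$
Here we used that $f'$ has Mellin transform $(1-s)\Gamma(s)\zeta(s)$. Integration in $n$ gives the first term.

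For $z\in\Omega$, apply Lemma 4.4 to $\sqrt\tau K$ and $\omega=e^{-n\tau q\xi_0}-e^{-\tau q\xi_0}$. We have
$$\|\omega\|_\infty\lesssim|\xi_0|\min(n\tau,1)e^{-c\tau},\qquad\|\nabla\omega\|_\infty\lesssim|\xi_0|\big(n\tau e^{-cn\tau}+\tau e^{-c\tau}\big).$$
After taking expectations and integrating against $d\tau/(\pi\tau^2)$, the error is $O(1+\ell\sqrt n)=O(1)$. The main terms are evaluated by
$$\int_0^\infty\omega\,\frac{d\tau}{\tau^{3/2}}=-2\sqrt{\pi q\xi_0}\,(\sqrt n-1),\qquad\int_0^\infty\omega\,\frac{d\tau}\tau=-\log n .$$
By rotation invariance of $\beta$, the first gives the term of order $\sqrt n$. The second gives $-\pi^{-1}\mathbb Ec_U(K)\log n$.

Apply Lemma 4.4 with $V=U$ and $\omega=1$. It shows that $-\pi^{-1}\mathbb Ec_U(K)$ is the constant term in the heat trace of $D(0,R)\setminus\overline U$, minus that of $D(0,R)$. By Lemma 2.2 it equals
$$-\frac1{12\pi}\int_{\partial U}\kappa\,ds+\sum_i\frac{1-(2-\alpha_i)^2}{24(2-\alpha_i)} .$$
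The claim follows from $\int_{\partial U}\kappa\,ds=2\pi-\pi\sum_i(1-\alpha_i)$. ∎

### 4.3. Removing the rounding

**Lemma 4.6.** *The values of $C_1n^2+C_2n\log n+C_3n$ for $V$ and for $U$ differ by $O(1)$.*

*Proof.* We have $u_{V^-}\le u_U\le u_{V^+}$, and
$$u_{V^+}(\varphi(w))=\frac2\pi\int_{\mathbb D}\log\Big|\frac{1-w\bar\zeta}{w-\zeta}\Big|\,(q\circ\varphi)|\varphi'|^2\,d^2\zeta .$$
For $|w-w_i|\lesssim\delta_i$, split the integral at $|\zeta-w_i|=C\delta_i$. This gives the bound $O(\ell_i^2+\delta_i\rho(w_i))=O(1/n)$. So all three functions are $O(1/n)$ within distance $O(\ell_i)$ of $p_i$.

Recall that $C_1=-\frac1{8\pi}\int|\nabla u|^2$. For two nested domains, the smaller solution is the Dirichlet projection of the larger solution $u$. Let $\chi$ be a cutoff equal to one on the modified regions and supported within distance $O(\ell_i)$ of the $p_i$. The two Dirichlet integrals then differ by at most
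$$\int|\nabla(\chi u)|^2=\int|\nabla\chi|^2u^2+4\int q\chi^2u=O(n^{-2}).$$
This settles the term $C_1n^2$.

Next,
$$C_2n\log n+C_3n=n\int\Big(1+\frac12\log\frac q{2\pi}\Big)d\mu-n\int\sigma\log(2\pi\sqrt n\,\sigma)\,ds .$$
The area term changes by $O(n\ell^2)=O(1)$.

The function $u_V-u_U$ is harmonic in $U\cap V$. Its boundary values are $O(1/n)$ in the modified regions and zero elsewhere. Beurling's estimate and the boundary gradient estimate give
$$n|\nabla(u_V-u_U)|\lesssim\frac1r\sum_k\Big(\frac{\ell_k}{|z-p_k|}\Big)^{1/2}\quad\text{if }|z-p_k|\ge C\ell_k\text{ for all }k.\tag{4.4}$$
Fix small disks $D_i$ around the $p_i$. By (4.4), the boundary term outside these disks changes by $o(1)$. Inside $D_i$, write
$$\log(2\pi\sqrt n\,\sigma)=\log\frac{2\pi}{\ell_i\sqrt n}+\log(n\ell_i\sigma).$$

By Green's theorem and (4.4), the mass $n\int_{D_i}\sigma\,ds$ changes by $O(n\ell_i^2+n^{-1/4})$. Since $\ell_i\sqrt n\le1$, the product of this change with the first logarithm is bounded.

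For the second logarithm, (4.3) shows that the range $r\le C\ell_i$ contributes $O(1)$ for both domains. On $r>C\ell_i$ we have $|\log(n\ell_i\sigma)|\lesssim\log(r/\ell_i)$. By (4.4), the change there is at most a constant times
$$\int_{C\ell_i}^1\Big((\ell_i/r)^{1/2}+n^{-1/4}\Big)\log\frac r{\ell_i}\,\frac{dr}r=O(1).\qquad∎$$

*Proof of Theorem 1.1.* We have $\rho\gtrsim1$ and $\langle\log\rho\rangle=O(1)$. Stirling's formula gives
$$\begin{aligned}n\langle\rho\log|\varphi'|\rangle-\langle\log\Gamma(n\rho)\rangle={}&-\mu(V)\,n\log n+\mu(V)\,n\\&-n\int_{\partial V}\sigma\log(2\pi\sigma)\,ds+\frac12\log n+O(1).\end{aligned}$$
Insert this and Lemmas 3.2, 4.3, 4.5 and 4.6 in Proposition 3.4, where $c_V=O(1)$. For both $V=V^+$ and $V=V^-$ we obtain
$$\log\tilde{\mathcal P}_n(V)=C_1n^2+C_2n\log n+C_3n+c_*\sqrt n\int_{\partial U}\sqrt q\,ds+\frac13\log n+\sum_iT_i+O(1).$$
Here $C_1,C_2,C_3$ are the constants of $U$, and
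$$\begin{aligned}T_i={}&\frac{(1-\alpha_i)^2}{24(2-\alpha_i)}\log n-\frac{(1-\alpha_i)^2}{6\alpha_i(2-\alpha_i)}\log\frac1{\ell_i}\\&+1_{\alpha_i<1/2}\Big(\frac{(1-2\alpha_i)^2}{16\alpha_i}+\frac{\cot\pi\alpha_i}{2\pi}\Big)\log n+1_{\alpha_i=1/2}\frac{\log\log n}4 .\end{aligned}$$
Substituting the values of $\ell_i$ gives
$$T_i=\mathfrak c(\alpha_i)\log n+1_{\alpha_i=1/2}\big(\tfrac14-\tfrac1{36}\big)\log\log n,$$
and $\frac14-\frac1{36}=\frac29$.

Since $\tilde{\mathcal P}_n(V^+)\le\tilde{\mathcal P}_n(U)\le\tilde{\mathcal P}_n(V^-)$, the expansion holds for $\tilde{\mathcal P}_n(U)$. By Lemma 2.3 it holds for $\mathcal P_n(U)$. Finally, comparison with (1.2) for a Ginibre disk identifies the absolute constant as $c_*=\mathcal J/(\sqrt2\,\pi)$. ∎
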